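\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\C}{\mathscr{C}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ball}{\mathrm{Ball}}
\DeclareMathOperator{\mw}{mw}
\DeclareMathOperator{\shortmw}{short-mw}
\let\le\leqslant
\let\ge\geqslant
\let\emptyset\varnothing
\let\preceq\preccurlyeq

\title{Characterisations of Bounded Merge-Width and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
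We prove that a graph class has bounded merge-width if and only if it has bounded flip-width, if and only if every weakly sparse class that it transduces has bounded expansion. The witnessing merge sequences can be chosen to be \emph{short}, and they can be chosen to be \emph{universal}, that is, to serve all radii at once. This confirms conjectures of Dreier and Toru\'nczyk and of Drabik et al. Our construction yields a polynomial-time approximation of merge-width whose guarantee does not depend on the size of the graph. We also show that linear neighbourhood complexity implies bounded radius-$1$ merge-width, and that classes of bounded merge-width have adjacency labels of length $\Oh(\log n)$. Using a recent theorem of Sylvester, Zamaraev and Zhukovskii, we deduce the Small Implicit Graph Conjecture.
\end{abstract}

\section{Introduction}

Classes of bounded merge-width, defined by Dreier and Toru\'nczyk~\cite{DT}, are a common generalisation of classes of bounded expansion and classes of bounded twin-width. The main theorem of Drabik, Dumas, Geniet, Nowakowski, Pilipczuk and Toru\'nczyk~\cite[Thm.~1.1]{variants} says that three other kinds of decompositions, called transient, partition, and definable, describe exactly the same classes. They conjectured that short and universal merge sequences can be added to this list.

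Since then, the picture for \emph{subpolynomial} width has been completed. Dreier, M\"ahlmann, Pilipczuk and Toru\'nczyk~\cite{DMPT}, building on their work with McCarty~\cite{DMMPT}, showed that graphs from a monadically dependent class have merge sequences of width $n^{o(1)}$, computable in polynomial time. This led to the tractability of first-order model checking on those classes~\cite{DMT}.

This paper treats \emph{constant} width. We extend the theorem of Drabik et al.\ by six further conditions. Two are the stronger decompositions that they conjectured to exist. The other four do not mention a decomposition at all. We begin with the definitions.

\subsection{Merge-width}
For a partition $\P$ and a set $X$, let $X/\P$ be the set of parts of $\P$ that meet $X$. We write $\P\preceq\Q$ when $\P$ refines $\Q$. A \emph{merge sequence} of \emph{length} $m$ for a graph $G=(V,E)$ consists of pairs $(\P_1,R_1),\dots,(\P_m,R_m)$ such that:
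\begin{itemize}[nosep]
\item $\P_1\preceq\dots\preceq\P_m$ are partitions of $V$, all parts of $\P_1$ are singletons, and $\P_m=\{V\}$;
\item $R_1\subseteq\dots\subseteq R_m\subseteq\binom V2$; and
\item for all $t$ and $A,B\in\P_t$, the pairs $ab\in\binom V2\setminus R_t$ with $a\in A$ and $b\in B$ are all edges or all non-edges.
\end{itemize}
Its \emph{radius-$r$ width} is the largest value of $|\Ball^r_{R_{t+1}}(v)/\P_t|$ for $t<m$ and $v\in V$, where the ball is taken in the graph $(V,R_{t+1})$. The least possible radius-$r$ width is $\mw_r(G)$. A class $\C$ has \emph{bounded merge-width} if each of the parameters $\mw_r$ is bounded on $\C$.

\subsection{Main result}

\begin{theorem}\label{thm:main}
For every graph class $\C$, the conditions below are equivalent:
\begin{enumerate}[nosep]
\item\label{i:mw} $\C$ has bounded merge-width,
\item\label{i:univ} $\C$ has universally bounded merge-width,
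\item\label{i:short} $\C$ has bounded short merge-width,
\item\label{i:fw} $\C$ has bounded flip-width,
\item\label{i:sparse} every weakly sparse class transduced from $\C$ has bounded expansion,
\item\label{i:nc} every class transduced from $\C$ has linear neighbourhood complexity,
\item\label{i:nu} $\C$ has linear derived complexity.
\end{enumerate}
\end{theorem}

The conditions are explained below; the remaining definitions are in Section~\ref{sec:prelim}.

\begin{description}[leftmargin=0pt]
\item[Universally bounded merge-width] asks for a function $f$ such that each $G\in\C$ has one merge sequence whose radius-$r$ width is at most $f(r)$ for all $r$. The implication \eqref{i:mw}$\to$\eqref{i:univ} is \cite[Conj.~4.2]{variants}. Its sparse counterpart is due to van den Heuvel and Kierstead~\cite{HK}.

\item[Short merge-width] also restricts the \emph{valency} of a merge sequence, which is the largest number of parts of some $\P_t$ inside one part of $\P_{t+1}$. For an $n$-vertex graph, $\shortmw_r(G)$ is the least $k$ for which there is a merge sequence with radius-$r$ width and valency at most $k$, and length at most $k\log_2n+k$. Condition~\eqref{i:short} says that each of these parameters is bounded on $\C$. The implication \eqref{i:mw}$\to$\eqref{i:short} is \cite[Conj.~4.5]{variants}. Its twin-width counterpart was proved in~\cite{tww2}.

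\item[Flip-width] is defined by a pursuit game, introduced by Toru\'nczyk~\cite{Tor}. The implication \eqref{i:fw}$\to$\eqref{i:mw} was conjectured in~\cite{DT}.

\item[The two conditions on transductions] also have a history. Condition~\eqref{i:sparse} is the \emph{dense analogue} of bounded expansion~\cite{GPT}, conjectured in~\cite{Tor,DT} to be equivalent to \eqref{i:fw} and \eqref{i:mw}. Condition~\eqref{i:nc} is the \emph{inherently linear neighbourhood complexity} of Dreier, Gajarsk\'y and Pilipczuk~\cite{DGP}, who studied it in monadically stable classes.

\item[Derived complexity] counts the classes produced by colour refinement without multiplicities. The \emph{derived partition} $\partial\P$ of a partition $\P$ of $V$ keeps $u$ and $v$ together if they lie in one part of $\P$ and
\[N(u)/\P=N(v)/\P\qquad\text{and}\qquad (V\setminus N(u))/\P=(V\setminus N(v))/\P.\]
For $S\subseteq V$, let $\Nn_S$ be the partition in which the vertices of $S$ are singletons and the other vertices are grouped by their neighbourhoods in $S$. Let $\nu_q(G)$ be the least integer such that
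\[|\partial^q\Nn_S|\le\nu_q(G)\cdot(|S|+1)\qquad\text{for all }S\subseteq V,\]
where $\partial^q$ is the $q$-th iterate of $\partial$. A class has \emph{linear derived complexity} if each $\nu_q$ is bounded on it. The case $q=0$ amounts to linear neighbourhood complexity.
\end{description}

The implications from \eqref{i:nu} to \eqref{i:univ} and \eqref{i:short} hold graph by graph, with polynomial bounds.

\begin{theorem}\label{thm:quant}
Given only an $n$-vertex graph $G$, one can compute in time $n^{\Oh(1)}$ a merge sequence of length at most $\log_2n+2$ whose radius-$r$ width is at most $(2\nu_{6r}(G))^{\Oh(r^2)}$ for every $r\ge1$. Moreover, $\shortmw_r(G)\le(2\nu_{24r+6}(G))^{\Oh(r^2)}$ for every $r\ge1$.
\end{theorem}

We do not know whether a single sequence can be universal and short at the same time: the universal sequence above has logarithmic length, but its valency may be large.

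The closest earlier construction is that of~\cite{DMPT}, and ours has the same outline. Neighbourhood complexity is used to find a chain of $\Oh(\log n)$ sets $S$, and the partitions $\Nn_S$ are turned into a merge sequence by the metric conversion of~\cite{variants}. In~\cite{DMPT} the sets are produced in successive rounds, and the bound on the width is a sum over the rounds, so it grows with $n$. We instead grow all the sets \emph{simultaneously}. As in the closure lemmas of sparsity theory~\cite{closure}, we keep adding vertices as long as some local condition fails. A repair at one level may cause new failures at other levels, and the main point is to count the repairs regardless. We do this with potentials that no insertion, at any level, can decrease.

The other main step is the implication \eqref{i:sparse}$\to$\eqref{i:nc}. It adapts the induction on VC-dimension from~\cite{DMMPT}, which loses a polylogarithmic factor in each step. We reduce this loss to a constant.

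\subsection{Applications}

\paragraph{Polynomial-time approximation of merge-width}
The approximation algorithm of \cite[Thm.~1.4]{variants} takes time $2^n\cdot n^{\Oh(1)}$, while the guarantees of the polynomial-time algorithms in~\cite{DMMPT,DMPT} depend on $n$. We avoid both drawbacks, although our dependence on the optimum and on the radius is much worse than in~\cite{variants}.

\begin{theorem}\label{thm:approx}
For every $r$ there are a radius $r'$ and a function $f_r$ such that, for every graph $G$, the merge sequence computed in Theorem~\ref{thm:quant} has radius-$r$ width at most $f_r(\mw_{r'}(G))$.
\end{theorem}

\paragraph{Radius-1 merge-width}
In classes of linear neighbourhood complexity, radius-$1$ merge-width was known to be $\Oh(\log n)$~\cite{DMMPT}. It is in fact bounded.

\begin{theorem}\label{thm:one}
Every graph $G$ satisfies $\mw_1(G)\le(2\nu_0(G))^{\Oh(1)}$.
\end{theorem}

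\paragraph{Quasi-isometries and adjacency labelling schemes}
Drabik et al.\ derived the first conclusion below from condition~\eqref{i:univ}, and the second from condition~\eqref{i:short} \cite[Thms.~1.6 and~1.5]{variants}. Theorem~\ref{thm:main} therefore gives the following; the second item was conjectured in~\cite{DT}.

\begin{corollary}\label{cor:labels}
Let $\C$ be a class of bounded merge-width, or equivalently of bounded flip-width.
\begin{enumerate}[nosep]
\item The graphs in $\C$ are $(13,12)$-quasi-isometric to graphs from a class of bounded expansion.
\item $\C$ has an adjacency labelling scheme with labels of $\Oh(\log n)$ bits.
\end{enumerate}
\end{corollary}

\paragraph{Small classes}
A class is \emph{small} if, for some $c$ and all $n$, it has at most $c^nn!$ members on the vertex set $[n]$. Sylvester, Zamaraev and Zhukovskii~\cite{SZZ} recently proved that small hereditary classes have linear neighbourhood complexity. Combining their theorem with ours settles the Small Implicit Graph Conjecture (see~\cite{BDSZ}), along a route suggested in~\cite{DT}.

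\begin{theorem}\label{thm:small}
Every small hereditary graph class has bounded merge-width, and hence an adjacency labelling scheme with labels of $\Oh(\log n)$ bits.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and partitions}
Graphs are finite, simple and non-empty, and $0\in\N$. In a graph $G=(V,E)$, put $e(u,v)=1$ if $uv\in E$ and $e(u,v)=0$ otherwise, so that $e(v,v)=0$. We write
\[D(u,v):=N(u)\mathbin{\triangle}N(v).\]
A vertex $v$ \emph{splits} a set $X$ if both $X\cap N(v)$ and $X\setminus N(v)$ are non-empty.

The coarsest common refinement of partitions $\P$ and $\Q$ is denoted by $\P\wedge\Q$. A \emph{transversal} of $\P$ has exactly one element in each part. No vertex of $S$ splits a part of $\Nn_S$; equivalently, $D(u,v)\cap S=\emptyset$ whenever $u,v$ lie in one part of $\Nn_S$. If $S\subseteq S'$ then $\Nn_{S'}\preceq\Nn_S$.

\subsection{VC-dimension and neighbourhood complexity}
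A set family $\mathcal F$ \emph{shatters} $Z$ if every subset of $Z$ has the form $F\cap Z$ with $F\in\mathcal F$. Its \emph{VC-dimension} is the largest size of a shattered set. The VC-dimension of a graph is that of its family of neighbourhoods.

\begin{lemma}[{\cite[Lem.~2.4]{HLW}}]\label{lem:hlw}
A family $\mathcal F$ of VC-dimension at most $d$ contains at most $d|\mathcal F|$ unordered pairs of sets that differ in exactly one element.
\end{lemma}

The \emph{trace} of a vertex $v$ on a set $A$ is $N(v)\cap A$. Let $\pi_G(m)$ be the largest number of distinct traces on a set of at most $m$ vertices. A class has \emph{linear neighbourhood complexity} if there is a constant $C$ with $\pi_G(m)\le Cm$ for all its members $G$ and all $m\ge1$.

\begin{theorem}[{\cite[Thm.~1.5]{BG}}]\label{thm:bg}
If $\mw_2(G)=k$, then $\pi_G(m)\le k2^{k+2}m$ for all $m\ge1$.
\end{theorem}

\subsection{Flips}
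A \emph{$\P$-flip} $H$ of $G$ is specified by a \emph{default} $\sigma(P,Q)=\sigma(Q,P)\in\{0,1\}$ for all $P,Q\in\P$. Distinct vertices $u\in P$ and $w\in Q$ are adjacent in $H$ when $e(u,w)\ne\sigma(P,Q)$. If $\Q\preceq\P$, then every $\P$-flip is a $\Q$-flip. The third requirement on a merge sequence says that $R_t$ contains the edge set of some $\P_t$-flip.

\begin{lemma}[{\cite[Lem.~5.2]{variants}, after \cite[Lem.~8]{sep}}]\label{lem:conversion}
Let $T$ be a transversal of $\P$, and let $\Q\preceq\P$ be a partition with no part split by a vertex of $T$. One can compute in polynomial time a $\Q$-flip $G'$ of $G$ such that the ends of each edge of $G'$ are at distance at most $6$ in every $\P$-flip of $G$.
\end{lemma}

The cited lemma uses the partition that divides each $P\in\P$ according to the traces on $T\setminus P$. Any $\Q$ as above refines it.

\subsection{Transductions and flip-width}
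A \emph{transduction} $\mathsf T$ is given by a first-order formula $\varphi(x,y)$ that may use adjacency and unary predicates. The graphs in $\mathsf T(G)$ arise by interpreting the predicates arbitrarily in $G$, joining distinct $u,v$ when $\varphi(u,v)\lor\varphi(v,u)$ holds, and taking an induced subgraph. A class is \emph{transduced from} $\C$ if it is contained in $\bigcup_{G\in\C}\mathsf T(G)$ for some $\mathsf T$. This relation between classes is transitive.

A class is \emph{weakly sparse} if some $K_{t,t}$ is a subgraph of none of its members. It has \emph{bounded expansion} if, for each $r$, the ratio $|E(J)|/|V(J)|$ is bounded over all graphs $J$ that become a subgraph of a member after subdividing each edge at most $r$ times.

In round $i$ of the \emph{flip-width game} of radius $r$ and width $k$, the flipper announces a flip $G_i$ of $G$ over a partition with at most $k$ parts. The runner then moves along a path of length at most $r$ in $G_{i-1}$, where $G_0=G$, and loses if the new position is isolated in $G_i$. A class has \emph{bounded flip-width} if for each $r$ some width lets the flipper win on all its members. We use the game only through the first two facts below.

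\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[nosep,label=(\alph*)]
\item Bounded merge-width implies bounded flip-width \textup{\cite[Thm.~7.6]{DT}}.
\item A class transduced from a class of bounded flip-width has bounded flip-width, and a weakly sparse class of bounded flip-width has bounded expansion \textup{\cite{Tor}}.
\item For each transduction $\mathsf T$ there are $s\in\N$ and a function $f$ with $\mw_2(H)\le f(\mw_s(G))$ for all $G$ and $H\in\mathsf T(G)$ \textup{(\cite[proof of Thm.~1.12]{DT}; see \cite[proof of Lem.~4.4]{variants})}.
\end{enumerate}
\end{theorem}

Part (c) and Theorem~\ref{thm:bg} are needed only for Theorem~\ref{thm:approx}.

\section{Derived Partitions and Weights}\label{sec:derived}
In Sections~\ref{sec:derived}--\ref{sec:merge} we fix an $n$-vertex graph $G=(V,E)$ and write $\nu_q=\nu_q(G)$. Note that $1\le\nu_0\le\nu_1\le\dots\le n$.

\subsection{Derived partitions}
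Derived partitions are useful for two reasons. First, they are monotone:
\begin{equation}\label{eq:mono}
\P\preceq\Q\quad\text{implies}\quad\partial\P\preceq\partial\Q,
\end{equation}
because $X/\P$ determines $X/\Q$. Second, they reduce the study of balls to radius one.

\begin{lemma}\label{lem:balls}
Let $H$ be a $\Q$-flip of $G$ and let $r\in\N$.
\begin{enumerate}[nosep,label=(\alph*)]
\item The set $\Ball^r_H(v)/\Q$ depends only on the part of $\partial^r\Q$ containing $v$.
\item If $|\Ball^1_H(v)/\partial^r\Q|\le k$ for all $v$, then $|\Ball^r_H(v)/\Q|\le k^r$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v\in P\in\Q$. A part $Q\ne P$ meets $\Ball^1_H(v)$ exactly when it meets $N(v)$, if $\sigma(P,Q)=0$, or meets $V\setminus N(v)$, if $\sigma(P,Q)=1$. This proves (a) for $r=1$.

Both statements are trivial for $r=0$. For $r\ge1$ we use induction and the identity
\[\Ball^r_H(v)/\Q=\bigcup_{w\in\Ball^1_H(v)}\Ball^{r-1}_H(w)/\Q.\]
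Each term depends only on the part of $\partial^{r-1}\Q$ containing $w$. The case $r=1$, applied to $\partial^{r-1}\Q$, now gives (a). In (b), the union has at most $k$ distinct terms, each of size at most $k^{r-1}$.
\end{proof}

\subsection{Weights}
A \emph{weight} is a function on the subsets of $V$ of the form
\[\omega(X)=\sum_{t\ge0}\delta^t\,|X/\Q_t|,\]
where $0<\delta<1$ and $\Q_0,\Q_1,\dots$ are partitions of $V$. Weights are monotone and subadditive, with $\omega(\emptyset)=0$ and $\omega(X)\ge1$ for $X\ne\emptyset$. Moreover, each non-empty set $X$ carries a probability measure $\mu_X$ such that
\begin{equation}\label{eq:measure}
\mu_X(Y)\le\omega(Y)/\omega(X)\qquad\text{for all }Y\subseteq V.
\end{equation}
To obtain it, for every $t$ and every $Q\in X/\Q_t$ place mass $\delta^t/\omega(X)$ on one vertex of $Q\cap X$.

We also need a standard form of the $\varepsilon$-net theorem~\cite{HW}, proved in Appendix~\ref{apx:net}.

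\begin{lemma}\label{lem:net}
There is an absolute integer constant $\kappa\ge1$ with the following property. Given $G$ and a rational probability measure $\mu$ on $V$, one can compute in polynomial time a set of at most $\kappa\nu_0$ vertices that meets every set $D(u,v)$ of measure more than $1/2$.
\end{lemma}

We call such a set a \emph{net} for $\mu$.

\section{Constructing a Hierarchy of Sets}\label{sec:hierarchy}
Let $\lambda\ge2$ be an integer, and let $L$ be the least integer with $\lambda^L>n$. Then $1\le L\le\log_2n+1$. A \emph{hierarchy} with ratio $\lambda$ is a chain $S_0\subseteq S_1\subseteq\cdots$ with $S_j=V$ for $j\ge L$. For $j,q\in\N$ it defines the partitions and weights
\[\P_j:=\Nn_{S_j},\qquad\omega_{j,q}(X):=\sum_{t\ge0}(2\lambda)^{-t}\,|X/\partial^q\P_{j+t}|.\]
From now on larger indices mean \emph{finer} partitions, so merge sequences will be read from index $L$ down to index $0$. This section proves the following.

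\begin{theorem}\label{thm:hierarchy}
Let $k_q:=(2\nu_q)^{\eta(q+1)}$, where $\eta$ is a sufficiently large absolute integer constant. Given $G$, one can compute in polynomial time a hierarchy with ratio $\lambda\le\Oh(\nu_0^2)$ such that for all $j,q\in\N$:
\begin{enumerate}[nosep,label=\textup{(H\arabic*)}]
\item\label{H1} $|S_j|<\lambda^j$, and $S_{j+1}$ contains a transversal of $\P_j$;
\item\label{H2} every vertex splits at most $k_0$ parts of $\P_j$;
\item\label{H3} $\omega_{j,q}(D(u,v))\le k_q$ whenever $u$ and $v$ lie in one part of $\P_j$.
\end{enumerate}
\end{theorem}

Property~\ref{H1} gives $S_0=\emptyset$, so $\P_0=\{V\}$. It also gives
\begin{equation}\label{eq:parts}
|\partial^q\P_j|\le\nu_q\lambda^j\qquad\text{for all }j,q\in\N.
\end{equation}

\subsection{The repair process}
The process takes integer parameters $c_q$ with $1\le c_q\le\nu_q$. For the existence statement one may take $c_q=\nu_q$; the algorithm will find suitable values by itself. Put
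\[\lambda:=14\kappa c_0^2,\qquad K_q:=(2^{q+5}c_q)^2.\]
We enforce three conditions for all $i,q\in\N$ with $i+q<L$. In them, $\omega$ stands for $\omega_{i,q}$.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} Every $P\in\P_i$ meets $S_{i+1}$.
\item\label{C2} Every vertex $v$ satisfies $\sum_{P\in\P_i}\min\{\omega(P\cap N(v)),\,\omega(P\setminus N(v))\}\le K_q$.
\item\label{C3} If $P\in\P_i$ and $\omega(P)>4K_q$, then $\omega(P\setminus D(u,v))>2K_q$ whenever $u,v$ lie in one part of $\P_{i+q+1}$.
\end{enumerate}

Start with $S_j=\emptyset$ for all $j<L$. To \emph{insert} a vertex \emph{at level $j$} is to add it to all sets $S_m$ with $m\ge j$. While some condition fails, choose any failure and \emph{repair} it:
\begin{itemize}[nosep]
\item if $P$ violates \ref{C1}, insert a vertex of $P$ at level $i+1$;
\item if $v$ violates \ref{C2}, insert $v$ at level $i$;
\item if $P$ violates \ref{C3}, insert at level $i+q+1$ a net for the measure $\mu_P$ given by the current weight $\omega_{i,q}$.
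\end{itemize}
The partitions and weights are recomputed after each repair. By~\eqref{eq:mono}, the partitions $\partial^q\P_j$ only get finer over time, so the weight of a fixed set never decreases.

\begin{lemma}\label{lem:repairs}
The process stops after at most $nL$ repairs. In terms of the final hierarchy:
\begin{enumerate}[nosep,label=(\alph*)]
\item for each $i$, condition \ref{C1} is repaired at most $2|\P_i|$ times;
\item for each $(i,q)$, condition \ref{C3} is repaired at most $2|\P_i|$ times;
\item for each $(i,q)$, condition \ref{C2} is repaired at most $2\omega_{i,q}(V)/\sqrt{K_q}$ times.
\end{enumerate}
\end{lemma}
\begin{proof}
Once repaired, a set $P$ or a vertex $v$ never again violates the same condition with the same indices. This is clear for \ref{C1}. For \ref{C2}, a vertex of $S_i$ splits no part of $\P_i$. For \ref{C3}, suppose that $u,v$ lie in one part of $\P_{i+q+1}$ at some time after the repair. Then $D(u,v)$ avoids the net, so $\mu_P(P\setminus D(u,v))\ge1/2$. By~\eqref{eq:measure}, the weight of $P\setminus D(u,v)$ exceeded $2K_q$ already at the time of the repair.

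Hence each repair enlarges one of $S_0,\dots,S_{L-1}$, and the process stops as claimed. The sets that are parts of $\P_i$ at some time form a laminar family of non-empty unions of final parts. There are at most $2|\P_i|$ of them, which proves (a) and (b).

For (c), write $\omega=\omega_{i,q}$ and consider the potential
\[\Phi:=\sum_{P\in\P_i}\sqrt{\omega(P)}.\]
No insertion decreases $\Phi$, since $\sqrt\omega$ is subadditive, $\P_i$ gets finer, and $\omega$ grows pointwise. For $0\le a\le b$ we have $\sqrt a+\sqrt b-\sqrt{a+b}\ge\frac12\sqrt a$. Suppose that $v$ violates \ref{C2} for $(i,q)$, and let $a_P$ be the term corresponding to $P$. Inserting $v$ separates $P\cap N(v)$ from $P\setminus N(v)$ for every $P$. Thus $\Phi$ increases by at least
\[\frac12\sum_P\sqrt{a_P}\ \ge\ \frac12\Big(\sum_Pa_P\Big)^{1/2}\ >\ \frac12\sqrt{K_q}.\]
At the end, $\Phi\le\sum_{P\in\P_i}\omega(P)=\omega(V)$, because $\omega(P)\ge1$ and all the partitions defining $\omega$ refine $\P_i$.
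\end{proof}

\subsection{Bounding the levels}
Lemma~\ref{lem:repairs} bounds the size of each level in terms of both the coarser and the finer levels. We resolve this circularity by looking at the level that is largest relative to $\lambda^j$.

\begin{lemma}\label{lem:sizes}
Suppose that every net used has at most $\kappa c_0$ vertices, and that the final hierarchy satisfies $|\partial^q\P_j|\le c_q(|S_j|+1)$ for all $q<L$ and $j\le L$. Then $|S_j|<\lambda^j$ for all $j$.
\end{lemma}
\begin{proof}
Let $M:=\max_{j\ge0}(|S_j|+1)/\lambda^j$, and suppose that $M>1$. The maximum is not attained at any $j\ge L$, since $\lambda^L\ge n+1$.

For $q<L$ and all $j$ we have $|\partial^q\P_j|\le c_qM\lambda^j$, and hence $\omega_{j,q}(V)\le2c_qM\lambda^j$. By Lemma~\ref{lem:repairs}(c), the number of vertices inserted at level $j$ by repairs of \ref{C2} is at most
\[\sum_{q<L}\frac{4c_qM\lambda^j}{2^{q+5}c_q}\le\frac14M\lambda^j.\]
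Let $1\le j<L$. Every vertex of $S_j\setminus S_{j-1}$ was inserted at level $j$. Repairs of \ref{C1} account for at most $2c_0M\lambda^{j-1}$ such vertices. Repairs of \ref{C3} insert at level $j$ only for the pairs $(i,j-i-1)$, so they account for at most $\kappa c_0\sum_{i<j}2c_0M\lambda^i\le4\kappa c_0^2M\lambda^{j-1}$ vertices. Altogether,
\[|S_j|+1\le(1+2c_0+4\kappa c_0^2)M\lambda^{j-1}+\tfrac14M\lambda^j\le\tfrac34M\lambda^j.\]
So the maximum is attained at $j=0$, and $M=|S_0|+1\ge2$. But only repairs of \ref{C2} insert at level $0$, which gives $M-1\le M/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hierarchy}]
Set all $c_q$ to $1$, run the process, and test the hypotheses of Lemma~\ref{lem:sizes}. A failed test identifies an index $q\le\log_2n$ with $c_q<\nu_q$. In that case, increase $c_q$ by one and start again. After $n^{\Oh(1)}$ runs the tests succeed. Each run takes polynomial time, since the series defining the weights are geometric from level $L$ on and can be summed exactly. Consider the last run.

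Property~\ref{H1} follows from Lemma~\ref{lem:sizes} and \ref{C1}. Properties \ref{H2} and \ref{H3} are trivial for $j\ge L$, so let $j<L$. Every part split by $v$ contributes at least $1$ to the sum in \ref{C2}. Taking $q=0$ gives \ref{H2}.

If $j\le q$, then \ref{H3} follows from $\omega_{j,q}(V)\le2\nu_q\lambda^q$, a consequence of~\eqref{eq:parts}. Otherwise, put $i:=j-q-1$, $\omega:=\omega_{i,q}$ and $K:=K_q$. Let $u,v$ lie in one part of $\P_j$, and let $D:=D(u,v)$.

Consider a part $P\in\P_i$. It contains a vertex of $S_{i+1}\subseteq S_j$, which is not in $D$. So if neither $u$ nor $v$ splits $P$, then $P\cap D=\emptyset$. By \ref{C2}, this leaves at most $2K$ parts. We claim that each of them satisfies $\omega(P\cap D)\le4K$, and for this we may assume $\omega(P)>4K$.

Let $X_u$ be the lighter of $P\cap N(u)$ and $P\setminus N(u)$, define $X_v$ likewise, and put $X:=X_u\cup X_v$. Then $\omega(X)\le2K$ by \ref{C2}. Both $e(u,\cdot)$ and $e(v,\cdot)$ are constant on $P\setminus X$, so $X$ contains $P\cap D$ or $P\setminus D$. The latter is excluded by \ref{C3}, and the claim follows. We conclude that
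\[\omega_{j,q}(D)\le(2\lambda)^{q+1}\,\omega(D)\le(2\lambda)^{q+1}\cdot8K^2\le k_q.\qedhere\]
\end{proof}

\section{From Hierarchies to Merge Sequences}\label{sec:merge}

\subsection{Flips with small balls}
We first turn bounds like \ref{H2} and \ref{H3} into a flip whose neighbourhoods have small weight. As in the proof of Lemma~\ref{lem:conversion}, each pair of parts is divided according to two representatives.

\begin{lemma}\label{lem:flip}
Let $T$ be a transversal of $\P$, and let $\Q\preceq\P$ have no part split by a vertex of $T$. Let $\omega$ be a weight. Suppose that each vertex splits at most $k$ parts of $\P$, and that $\omega(D(u,v))\le k$ whenever $u,v$ lie in one part of $\P$. Then there is a $\Q$-flip $H$ such that, for every vertex $u$:
\begin{enumerate}[nosep,label=(\alph*)]
\item $u$ splits every part of $\P$ that meets $N_H(u)$, and
\item $\omega(N_H(u))\le4k^2$.
\end{enumerate}
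\end{lemma}
\begin{proof}
Consider parts $P,Q\in\P$, possibly equal, with representatives $x\in P\cap T$ and $y\in Q\cap T$. For $a,b\in\{0,1\}$ define the \emph{blocks}
\[U:=\{u\in P: e(u,y)=a\},\qquad W:=\{w\in Q: e(x,w)=b\}.\]
Blocks are unions of parts of $\Q$, so we obtain a $\Q$-flip by choosing one default for each unordered pair $\{U,W\}$ of non-empty blocks arising in this way. We will ensure the following, together with the symmetric statement for the vertices of $W$:
\begin{equation}\label{eq:block}
\text{for $u\in U$, the set $N_H(u)\cap W$ has weight at most $2k$, and is empty unless $u$ splits $Q$.}
\end{equation}
This gives (a). It also gives (b), since $u$ splits at most $k$ parts, each consisting of two blocks.

For $u\in U$ and $w\in W$ we have
\begin{equation}\label{eq:exception}
e(u,w)\ne a\iff u\in D(w,y),\qquad e(u,w)\ne b\iff w\in D(u,x).
\end{equation}
Both $D(w,y)$ and $D(u,x)$ have weight at most $k$. Also, $e(u,w)=a$ if $u$ does not split $Q$, and $e(u,w)=b$ if $w$ does not split $P$. Hence, if $a=b$, this common value is a suitable default.

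Let $a\ne b$. Call $W$ \emph{good} if $\omega(W)\le2k$ and all its vertices split $P$. In this case the default $a$ is suitable. Indeed, \eqref{eq:block} is then immediate, while each $w\in W$ splits $P$ and has $N_H(w)\cap U\subseteq D(w,y)$. Symmetrically, the default $b$ is suitable if $U$ is good, meaning that $\omega(U)\le2k$ and all its vertices split $Q$.

It remains to find a good block. If some $u\in U$ does not split $Q$, then $e(u,w)=a\ne e(x,w)$ for all $w\in W$. So $W\subseteq D(u,x)$, and $W$ is good. Symmetrically, $U$ is good if some $w\in W$ does not split $P$. Otherwise, it suffices to find a block of weight at most $2k$. Draw $u$ and $w$ independently from $\mu_U$ and $\mu_W$. One of the two events in~\eqref{eq:exception} always occurs, so~\eqref{eq:measure} gives $1\le k/\omega(U)+k/\omega(W)$, as required.
\end{proof}

For the rest of the section, fix the hierarchy given by Theorem~\ref{thm:hierarchy}.

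\begin{corollary}\label{cor:flips}
For all $j,q\in\N$ there is a $\P_j$-flip $H_{j,q}$ such that
\begin{equation}\label{eq:ballbound}
|\Ball^r_{H_{j,q}}(v)/\partial^p\P_{j+t}|\le\big(5k_q^2(2\lambda)^{t+1}\big)^r
\end{equation}
for all $v\in V$ and $p,r,t\in\N$ with $p+r\le q$. If $j\ge1$ and $vw$ is an edge of $H_{j,q}$, then $v$ splits the part of $\P_{j-1}$ containing $w$.
\end{corollary}
\begin{proof}
For $j\ge1$, apply Lemma~\ref{lem:flip} with $\P=\P_{j-1}$, $\Q=\P_j$, a transversal $T\subseteq S_j$, the weight $\omega_{j-1,q}$, and $k=k_q$. By the definition of this weight, the resulting flip $H$ satisfies
\[|\Ball^1_H(v)/\partial^q\P_{j+t}|\le1+4k_q^2(2\lambda)^{t+1}\le5k_q^2(2\lambda)^{t+1}.\]
For $j=0$, the same bound holds for $H=G$ by~\eqref{eq:parts}. Now use Lemma~\ref{lem:balls}(b) with $\Q=\partial^p\P_{j+t}$.
\end{proof}

\subsection{Universal merge sequences}
The flips $H_{j,q}$ depend on $q$. Following \cite[Sec.~5]{variants}, we replace them by flips that compare well with all of them. For $1\le j<L$, let $G_j$ be the $\P_j$-flip given by Lemma~\ref{lem:conversion} for $\P_{j-1}$ and a transversal contained in $S_j$. Let $G_0:=G$ and let $G_L$ be edgeless; these are a $\P_0$-flip and a $\P_L$-flip, respectively. Put
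\[R_j:=\bigcup_{j\le m\le L}E(G_m).\]
Then $(\P_L,R_L),\dots,(\P_0,R_0)$ is a merge sequence. For $m\ge j\ge1$, every $\P_{j-1}$-flip is a $\P_{m-1}$-flip. Therefore
\begin{equation}\label{eq:six}
\Ball^r_{R_j}(v)\subseteq\Ball^{6r}_H(v)\qquad\text{for all $j\ge1$ and all $\P_{j-1}$-flips $H$.}
\end{equation}

\begin{lemma}\label{lem:universal}
For every $r\ge1$, this merge sequence has radius-$r$ width at most $(2\nu_{6r})^{\Oh(r^2)}$.
\end{lemma}
\begin{proof}
We bound $|\Ball^r_{R_j}(v)/\P_{j+1}|$ for $0\le j<L$. For $j=0$ it is at most $|\P_1|\le\nu_0\lambda$. For $j\ge1$, apply~\eqref{eq:six} to $H_{j-1,6r}$, and then~\eqref{eq:ballbound} with $p=0$ and $t=2$. The resulting bound is $(5k_{6r}^2(2\lambda)^3)^{6r}$.
\end{proof}

\subsection{Short merge sequences}
To bound the valency, we keep the sets $R_j$ and delay some of the merges. The danger is that a ball might then meet many unmerged parts. We prevent this by merging only inside the parts of a derived partition, and by covering each ball with \emph{entire} parts of such a partition.

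\begin{lemma}\label{lem:short}
For every $r\ge1$ we have $\shortmw_r(G)\le(2\nu_{24r+6})^{\Oh(r^2)}$.
\end{lemma}
\begin{proof}
Put $p:=12r$, $q:=2p+6$, $\T_m:=\partial^p\P_m$ and $C:=(10k_q^2\lambda)^{p+6}$. By~\eqref{eq:ballbound},
\begin{equation}\label{eq:growth}
|\Ball^{p+6}_{H_{j,q}}(y)/\T_{j+t}|\le C^{t+1}\qquad\text{for all $y\in V$ and $j,t\in\N$.}
\end{equation}

We define partitions $\Q_m\preceq\T_m$ for $m=L,\dots,1$. Let $\Q_L$ consist of singletons. Suppose that $\Q_{m+1}$ is defined; it refines $\T_m$ by~\eqref{eq:mono}. Inside each part of $\T_m$, arrange the parts of $\Q_{m+1}$ into groups of exactly $2C$, with at most one smaller group. The unions of the groups form $\Q_m$.

If $Z$ is a union of parts of $\T_m$ and $m<L$, then $|Z/\Q_m|\le|Z/\T_m|+|Z/\Q_{m+1}|/(2C)$. Since $Z$ is also a union of parts of $\T_{m+1}$, induction gives
\begin{equation}\label{eq:groups}
|Z/\Q_m|\le\sum_{t\ge0}(2C)^{-t}\,|Z/\T_{m+t}|\qquad\text{for }1\le m\le L.
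\end{equation}
In particular, $|\Q_1|\le2\nu_p\lambda\le2C$ by~\eqref{eq:parts}. Put $\Q_0:=\{V\}$. As $\Q_m\preceq\P_m$ for all $m$, the pairs $(\Q_L,R_L),\dots,(\Q_0,R_0)$ form a merge sequence. Its valency is at most $2C$ and its length is at most $\log_2n+2$.

It remains to show that $|B/\Q_{i+1}|\le2C^3$ for every ball $B=\Ball^r_{R_i}(v)$ with $i<L$. We may assume that $i\ge1$ and $B\ne\{v\}$. Let $j\ge i$ be the largest index with $\Ball^r_{R_j}(v)=B$. Then $j<L$, since $R_L=\emptyset$. By maximality, there is a pair $xy\in R_j\setminus R_{j+1}$ with $x,y\in B$.

This pair is an edge of $G_j$ but not of $G_{j+1}$. Both graphs are $\P_{j+1}$-flips, so they have opposite defaults on the parts of $\P_{j+1}$ containing $x$ and $y$. Let $X$ be the part containing $x$. Each vertex of $X\setminus\{y\}$ is then adjacent to $y$ in $G_j$ or in $G_{j+1}$, so $X\subseteq\Ball^1_{R_j}(y)$.

Let $H:=H_{j-1,q}$, and let $Z$ be the set of vertices at distance at most $p$ from $X$ in $H$. By~\eqref{eq:six},
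\[B\subseteq\Ball^{2r}_{R_j}(x)\subseteq Z\subseteq\Ball^{p+6}_H(y).\]
A vertex $z$ lies in $Z$ exactly when $X\in\Ball^p_H(z)/\P_{j+1}$. So by Lemma~\ref{lem:balls}(a), the set $Z$ is a union of parts of $\T_{j+1}$. As $\Q_{j+1}\preceq\Q_{i+1}$, inequalities \eqref{eq:groups} and~\eqref{eq:growth} give
\[|B/\Q_{i+1}|\le|Z/\Q_{j+1}|\le\sum_{t\ge0}(2C)^{-t}\,C^{t+3}=2C^3.\qedhere\]
\end{proof}

\section{From Sparse Transductions to Derived Complexity}\label{sec:logic}
This section proves the implications \eqref{i:sparse}$\to$\eqref{i:nc}$\to$\eqref{i:nu} of Theorem~\ref{thm:main}.

\subsection{Common refinements of definable partitions}
A formula $\varepsilon(x,y)$ \emph{defines} a partition of a set $B\subseteq V(G)$ if, for some interpretation of its unary predicates in $G$, two vertices of $B$ satisfy $\varepsilon$ exactly when they lie in the same part. We use condition~\eqref{i:sparse} only through the next lemma.

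\begin{lemma}\label{lem:meet}
Let $\C$ satisfy condition~\eqref{i:sparse}. For all formulas $\varepsilon_1,\varepsilon_2$ there is a constant $C$ such that, whenever they define partitions $\P_1,\P_2$ of the same set in a graph from $\C$,
\[|\P_1\wedge\P_2|\le C\,(|\P_1|+|\P_2|).\]
\end{lemma}
\begin{proof}
Suppose that the inequality fails for some $C\ge2$; we show that $C$ is bounded. Consider the bipartite graph with sides $\P_1$ and $\P_2$ in which intersecting parts are adjacent. It has $|\P_1\wedge\P_2|$ edges, so it has a subgraph $J$ of minimum degree more than $C$. By Hall's theorem, we can assign pairwise distinct incident edges to the nodes of $J$. Deleting these edges leaves a graph $J'$ with at least $(C/2-1)|V(J')|$ edges.

Represent each edge $PQ$ of $J$ by a vertex of $P\cap Q$. The representatives are distinct. Give a representative colour $i\in\{1,2\}$ if its edge was assigned to a node on the side $\P_i$, and colour $0$ otherwise. Join a vertex of colour $0$ to a vertex of colour $i$ when they lie in one part of $\P_i$. The graph so obtained is the $1$-subdivision of $J'$, and it is produced by a transduction depending only on $\varepsilon_1$ and $\varepsilon_2$.

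These $1$-subdivisions contain no $K_{2,2}$, so they form a class of bounded expansion. This bounds $|E(J')|/|V(J')|$, and hence $C$.
\end{proof}

\subsection{Linear neighbourhood complexity}
The next proof follows the plan of~\cite{DMMPT}: find many pairs of traces that differ in one element, and group the vertices by this element to lower the VC-dimension. The new point is to start from a set with the largest number of traces per element. Together with Lemma~\ref{lem:meet}, this forces such pairs to appear while a constant fraction of the set is still present.

\begin{theorem}\label{thm:linear}
Every class $\C$ satisfying condition~\eqref{i:sparse} has linear neighbourhood complexity.
\end{theorem}
\begin{proof}
The partition by traces on a set $Y$ is defined by a fixed formula with a predicate for $Y$. Applying Lemma~\ref{lem:meet} to the two halves of a shattered set of size $2m$ gives $4^m\le2C\cdot2^m$. Hence the graphs in $\C$ have VC-dimension at most some $d\ge1$.

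Let $G\in\C$. Let $\tau(Y)$ be the number of traces on $Y$, and choose a non-empty set $A$ maximising $\Lambda:=\tau(A)/|A|$. Put $a:=|A|$. Then $\tau(Y)\le\Lambda|Y|+1$ for every $Y$, and our task is to bound $\Lambda$.

\begin{claim}\label{clm:stages}
For each $k\in\{0,\dots,d\}$ there are a formula $\varepsilon_k$ and positive constants $C_k,\gamma_k,\Lambda_k$, depending only on $\C$, with the following property. If $\Lambda\ge\Lambda_k$, then there are sets $X\subseteq A$ and $B\subseteq V(G)$ and a partition $\K$ of $B$ defined by $\varepsilon_k$ such that:
\begin{enumerate}[nosep,label=(\alph*)]
\item $|\K|\le C_ka$ and $|B|\ge\gamma_k\Lambda a$;
\item within each part of $\K$, the traces on $X$ are pairwise distinct and form a family of VC-dimension at most $d-k$.
\end{enumerate}
\end{claim}

For $k=d$, item (b) makes all parts singletons, so $\gamma_d\Lambda\le C_d$. Thus the claim implies the theorem, and we prove it by induction. For $k=0$, take $X=A$, let $B$ contain one vertex with each trace on $A$, and let $\K=\{B\}$. Now let $X,B,\K$ be given for some $k<d$.

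\medskip\noindent\emph{Finding many close pairs.}
For $Y\subseteq X$, let $\K_Y$ be the refinement of $\K$ by traces on $Y$. Then $|\K_X|=|B|$. By Lemma~\ref{lem:meet}, there is a constant $C$ with
\[|\K_Y|\le C\,(C_ka+\Lambda|Y|+1).\]
Put $\theta:=\gamma_k/(4C)$. If $\Lambda$ exceeds a suitable constant, it follows that
\begin{equation}\label{eq:few}
|\K_Y|<\gamma_k\Lambda a/2\qquad\text{whenever }|Y|\le\theta a.
\end{equation}
Starting from $Y=X$, repeatedly delete an element whose deletion lowers $|\K_Y|$ by less than $\gamma_k\Lambda/2$. The final set $Y$ has $|\K_Y|\ge\gamma_k\Lambda a/2$, so $|Y|>\theta a$ by~\eqref{eq:few}.

Let $B_0$ be a transversal of $\K_Y$. Define a graph $\Gamma$ on $B_0$ by joining two vertices of the same part of $\K$ when their traces on $Y$ differ in exactly one element, called the \emph{label} of the edge. Each $y\in Y$ labels exactly $|\K_Y|-|\K_{Y\setminus\{y\}}|\ge\gamma_k\Lambda/2$ edges. Hence $|E(\Gamma)|\ge\theta\gamma_k\Lambda a/2$.

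\medskip\noindent\emph{Selecting one label per vertex.}
Let $B_1$ be the set of non-isolated vertices of $\Gamma$. Applying Lemma~\ref{lem:hlw} inside each part of $\K$ gives $|E(\Gamma)|\le d|B_1|$. So at least half of the vertices of $B_1$ have degree at most $4d$.

Choose $Y'\subseteq Y$ by keeping each element independently with probability $1/(4d)$. The edges at a vertex have distinct labels. Thus a vertex of degree between $1$ and $4d$ has exactly one incident label in $Y'$ with probability at least $\frac1{4d}(1-\frac1{4d})^{4d-1}\ge\frac1{12d}$. We can therefore fix $Y'$ so that the set $B'$ of vertices with exactly one incident label in $Y'$ satisfies
\[|B'|\ge\frac{|B_1|}{24d}\ge\frac{\theta\gamma_k}{48d^2}\,\Lambda a.\]
For $b\in B'$, denote this label by $y(b)$.

\medskip\noindent\emph{The new partition.}
Let $\mathcal L$ partition $B'$ according to the pair $(y(b),e(b,y(b)))$. It has at most $2a$ parts. It is defined by a formula built from $\varepsilon_k$ and predicates for $B_0$, $Y$ and $Y'$. Let $\K'$ be the common refinement of $\mathcal L$ and the restriction of $\K$ to $B'$. Then $\K'$ is also defined by a fixed formula, and Lemma~\ref{lem:meet} gives $|\K'|\le C_{k+1}a$ for a constant $C_{k+1}$.

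We check (b) for $Y,B',\K'$. Let $K'\in\K'$ be contained in $K\in\K$, and let $y$ be its common label. The traces of $K'$ on $Y$ are distinct, as $K'\subseteq K\cap B_0$. Suppose that they shatter $Z\subseteq Y$. They all agree on $y$, so $y\notin Z$. Each vertex of $K'$ has a $\Gamma$-neighbour in $K$ whose trace differs exactly in $y$. Hence the traces of $K$ shatter $Z\cup\{y\}$, and $|Z|\le d-k-1$. This proves Claim~\ref{clm:stages}.
\end{proof}

\subsection{Counting derived parts}
Given $G$ and $S$, write $u\sim_qv$ when $u$ and $v$ lie in one part of $\partial^q\Nn_S$. Define
\[\alpha_q(u,y):\iff\exists w\,(E(u,w)\land w\sim_qy),\qquad\beta_q(u,y):\iff\exists w\,(\neg E(u,w)\land w\sim_qy).\]
Then
\begin{equation}\label{eq:formulas}
\begin{aligned}
u\sim_0v&\iff u=v\ \lor\ \big(u,v\notin S\land\forall y\in S\,(E(u,y)\leftrightarrow E(v,y))\big),\\
u\sim_{q+1}v&\iff u\sim_qv\ \land\ \forall y\,(\alpha_q(u,y)\leftrightarrow\alpha_q(v,y))\ \land\ \forall y\,(\beta_q(u,y)\leftrightarrow\beta_q(v,y)).
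\end{aligned}
\end{equation}
So each of these relations is given by a fixed first-order formula with a predicate for $S$.

\begin{lemma}\label{lem:derived}
There are transductions $\mathsf T_0,\mathsf T_1,\dots$ such that the following hold for all graphs $G$ and integers $C$.
\begin{enumerate}[nosep,label=(\alph*)]
\item If $\pi_G(m)\le Cm$ for all $m\ge1$, then $\nu_0(G)\le C+1$.
\item If $\pi_H(m)\le Cm$ for all $H\in\mathsf T_q(G)$ and $m\ge1$, then $\nu_{q+1}(G)\le3(C+1)\,\nu_q(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $|\Nn_S|\le|S|+\pi_G(|S|)$. For (b), let $\Q:=\partial^q\Nn_S$. In each part of $\Q$ with at least three vertices, pick three and give them the colours $1$, $2$ and $3$. Give colour $4$ to all vertices of the remaining parts. The set $A$ of coloured vertices has size at most $3|\Q|$.

Define a graph $H$ by joining $u\notin A$ to $y\in A$ when $u\sim_qy$, $\alpha_q(u,y)$, $\beta_q(u,y)$ or $E(u,y)$ holds, according to whether $y$ has colour $1$, $2$, $3$ or $4$. This describes a transduction $\mathsf T_q$. For $u\notin A$, the trace of $u$ on $A$ in $H$ determines the part of $\partial\Q$ containing $u$. Hence $|\partial\Q|\le|A|+C|A|\le3(C+1)|\Q|$.
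\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
The sequence $(\P_L,R_L),\dots,(\P_0,R_0)$ has length $L+1\le\log_2n+2$. It is computed in polynomial time by Theorem~\ref{thm:hierarchy} and Lemma~\ref{lem:conversion}, neither of which refers to a radius. The two bounds are Lemmas~\ref{lem:universal} and~\ref{lem:short}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each of \eqref{i:univ} and \eqref{i:short} implies \eqref{i:mw} by definition. Theorem~\ref{thm:known} gives \eqref{i:mw}$\to$\eqref{i:fw}$\to$\eqref{i:sparse}. By transitivity, condition~\eqref{i:sparse} passes from $\C$ to every class transduced from $\C$, so Theorem~\ref{thm:linear} gives \eqref{i:sparse}$\to$\eqref{i:nc}. Lemma~\ref{lem:derived} and induction on $q$ give \eqref{i:nc}$\to$\eqref{i:nu}. Finally, \eqref{i:nu} implies both \eqref{i:univ} and \eqref{i:short} by Theorem~\ref{thm:quant}.
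\end{proof}

\section{Applications}

\subsection{Approximating merge-width}
\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Apply Theorem~\ref{thm:known}(c) to $\mathsf T_0,\dots,\mathsf T_{6r-1}$, and let $r'\ge2$ be at least as large as all the resulting radii. By Theorem~\ref{thm:bg}, the hypotheses of Lemma~\ref{lem:derived} hold for all $q<6r$ with a constant $C$ depending only on $r$ and $\mw_{r'}(G)$. So $\nu_{6r}(G)$ is bounded in terms of $r$ and $\mw_{r'}(G)$, and Theorem~\ref{thm:quant} applies.
\end{proof}

\subsection{Radius-1 merge-width}
At radius one we can do without Lemma~\ref{lem:conversion}, and hence without $\nu_q$ for $q>0$.

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Take the hierarchy of Theorem~\ref{thm:hierarchy} and the flips of Corollary~\ref{cor:flips}. Put $R'_j:=\bigcup_{j\le m\le L}E(H_{m,0})$. Then $(\P_L,R'_L),\dots,(\P_0,R'_0)$ is a merge sequence.

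Fix $j<L$ and a vertex $v$. By~\eqref{eq:ballbound}, the radius-$1$ balls around $v$ in $H_{j,0}$ and in $H_{j+1,0}$ each meet at most $20k_0^2\lambda^2$ parts of $\P_{j+1}$. If $vw$ is an edge of $H_{m,0}$ with $m\ge j+2$, then $v$ splits the part of $\P_{m-1}$ containing $w$. It therefore also splits the part of $\P_{j+1}$ containing $w$. By \ref{H2}, there are at most $k_0$ such parts. Hence
\[|\Ball^1_{R'_j}(v)/\P_{j+1}|\le40k_0^2\lambda^2+k_0\le(2\nu_0(G))^{\Oh(1)}.\qedhere\]
\end{proof}

\subsection{Small classes and adjacency labelling schemes}
We rely on the following recent result, which is used nowhere else in the paper.

\begin{theorem}[{\cite[Thm.~1]{SZZ}}]\label{thm:szz}
Every small hereditary graph class has linear neighbourhood complexity.
\end{theorem}

To reach the parameters $\nu_q$, we pass to \emph{binary structures}: finite sets equipped with a fixed finite list of binary relations. A class of such structures is \emph{hereditary} if it is closed under isomorphisms and induced substructures, and \emph{small} is defined as for graphs. The \emph{type} of an element $w$ over a set $A$ records the truth values of $\rho(w,a)$ and $\rho(a,w)$ for all relations $\rho$ and all $a\in A$. In the next two lemmas, $\mathscr S$ is a hereditary class with at most $c^nn!$ members on $[n]$ for each $n$.

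\begin{lemma}\label{lem:types}
There is a constant $C$ such that in each member of $\mathscr S$ there are at most $C|A|$ types over any non-empty set $A$.
\end{lemma}
\begin{proof}
Let $\rho_1,\dots,\rho_k$ list the relations and their transposes. For $M\in\mathscr S$, consider the graph on $M\times\{0,\dots,k\}$ whose edges join $(w,0)$ to $(a,j)$ when $j\ge1$ and $\rho_j(w,a)$ holds. The type of $w$ over $A$ is determined by the trace of $(w,0)$ on $A\times[k]$. By Theorem~\ref{thm:szz}, it suffices to show that the hereditary closure of these graphs is small.

A graph on $[n]$ in this closure is specified by a structure $M\in\mathscr S$ on some set $[m]$ and an injection $h\colon[n]\to[m]\times\{0,\dots,k\}$. By heredity, we may require every element of $[m]$ to occur as a first coordinate, so $m\le n$. For each $m$ there are at most $c^mm!\cdot2^{(k+1)m}n!$ such pairs $(M,h)$. The $m!$ relabellings of a pair are distinct and specify the same graph. Hence there are at most $n!\sum_{m\le n}(2^{k+1}c)^m$ graphs.
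\end{proof}

\begin{lemma}\label{lem:compose}
Let $\rho,\rho'$ be two of the relations. Expand every member of $\mathscr S$ by the composition $\{(x,y):\exists w\,(\rho(x,w)\land\rho'(w,y))\}$. The hereditary closure of the resulting class is small.
\end{lemma}
\begin{proof}
Let $F$ be a member of this closure on $[n]$, induced in the expansion of $M\in\mathscr S$. Restrict $M$ to $[n]$ together with one element of each type over $[n]$ that occurs outside $[n]$. By Lemma~\ref{lem:types}, this keeps $m\le Cn$ extra elements. The restriction does not change the composition on $[n]$, so it determines $F$.

The extra elements have distinct types over $[n]$. Numbering them by $n+1,\dots,n+m$ in all possible ways therefore gives $m!$ distinct members of $\mathscr S$, each of which determines $F$. So the number of structures $F$ is at most
\[\sum_{m\le Cn}\frac{c^{n+m}(n+m)!}{m!}\le n!\sum_{m\le Cn}(2c)^{n+m}.\qedhere\]
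\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Let $\C$ be small and hereditary. For $G=(V,E)\in\C$ and $S\subseteq V$, consider the structure on $V$ with three relations: adjacency, equality, and $V\times S$. These structures form a small hereditary class. Adding transposes or Boolean combinations of the relations keeps a class small and hereditary.

For each $q$, the relations $\sim_q$, $\alpha_q$ and $\beta_q$ arise from the three initial ones by a fixed sequence of transpositions, Boolean combinations and compositions. This follows from~\eqref{eq:formulas}, since $\forall y\,(\rho(u,y)\leftrightarrow\rho(v,y))$ is the negation of
\[\exists y\,(\rho(u,y)\land\neg\rho(v,y))\ \lor\ \exists y\,(\neg\rho(u,y)\land\rho(v,y)).\]
By repeated use of Lemma~\ref{lem:compose}, all the structures $(V,\sim_q,\alpha_q,\beta_q)$ lie in one small hereditary class.

In such a structure, the type of a vertex over a transversal of $\partial^q\Nn_S$ determines its part of $\partial^{q+1}\Nn_S$. Lemma~\ref{lem:types} thus gives $|\partial^{q+1}\Nn_S|\le C_q|\partial^q\Nn_S|$, where $C_q$ depends only on $\C$ and $q$. The parameter $\nu_0$ is bounded on $\C$ by Theorem~\ref{thm:szz}, so every $\nu_q$ is bounded on $\C$. Theorem~\ref{thm:main} and Corollary~\ref{cor:labels} complete the proof.
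\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:net}}\label{apx:net}
We use repeated halving, as in~\cite{Mat}. The argument is included to show that the running time is a fixed polynomial and that $\nu_0$ need not be known.

Hoeffding's inequality, derandomised by conditional expectations~\cite{Rag}, gives the following. Given a rational probability measure, $N$ sets and an integer $t\ge1$, one can compute a multiset of $t$ points whose uniform measure differs from the given one by $\Oh(\sqrt{\log(2N)/t})$ on each of the sets. The time is polynomial in $t$ and the size of the input.

Apply this to $\mu$ and the at most $n^2$ sets $D(u,v)$, with $t$ the least power of two that is at least $n$. Then repeatedly apply it to the uniform measure on the current multiset, halving $t$ each time until $t=1$. On the support of a multiset of size $2t$, the sets $D(u,v)$ have at most $(\nu_0(2t+1))^2$ distinct restrictions. So the total error of the multiset of size $t$, relative to $\mu$, is at most
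\[\sum_{j\ge0}\Oh\bigg(\sqrt{\frac{\log(2\nu_02^jt)}{2^jt}}\bigg)=\Oh\bigg(\sqrt{\frac{\log(2\nu_0t)}{t}}\bigg).\]
For a large absolute constant $\kappa$, this is at most $1/2$ whenever $t\ge\kappa\nu_0/2$. The support of such a multiset meets every $D(u,v)$ of measure more than $1/2$.

Among $V$ and the computed supports, output a smallest set with the required property, which can be tested directly. If $n\le\kappa\nu_0$, then $V$ is small enough. Otherwise, one of the multisets has size between $\kappa\nu_0/2$ and $\kappa\nu_0$. \qed

\end{document}
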